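\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\hPhi}{\widehat\Phi}
\newcommand{\term}[1]{\textbf{\textit{#1}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

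\title{Normalization of vector fields with rational invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37G05, 70K45, 34C14, 37F50}
\keywords{Normal form, torus action, geometric structure, small divisors, Darboux integrability}

\begin{abstract}
Zung proved that a rationally integrable analytic vector field has a convergent normalization at a singular point. We replace integrability by a necessary and sufficient condition. To each meromorphic geometric structure preserved by a vector field we attach an algebraic set, the spectrum of the associated torus action on the symmetries of the structure. An analytic normalization exists if and only if one of these spectra is trivial, and it is enough that the weights of the torus stay away from one of them in the sense of Bruno. Zung's theorem and the Siegel--Bruno theorem are special cases. We also answer Zung's question about Darboux-integrable systems, by determining exactly the eigenvalues for which all such systems are analytically normalizable.
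\end{abstract}
\maketitle

\section{Introduction}

Our results are stated in terms of the torus action which Zung \cite{ZungPD,ZungB} attached to a singular point, so we begin by describing it. Let $X$ be an analytic vector field on $(\bbC^n,0)$ with $X(0)=0$. Choose linear coordinates in which the semisimple part of its linear part is $S=\sum_j\lambda_jx_j\partial_j$. We assume $\lambda\neq0$, since otherwise there is nothing to normalize. As a derivation of $\hO=\bbC[[x_1,\dots,x_n]]$, the field $X$ has a Jordan decomposition $X=X^S+X^N$. A Poincar\'e--Birkhoff (or Poincar\'e--Dulac) \term{normalization} is a diffeomorphism $\hPhi$, tangent to the identity, such that $\hPhi^*X^S=S$. Formal normalizations always exist.

Let $\gamma_1,\dots,\gamma_\tau$ be a basis of the group $\sum_j\bbZ\lambda_j$, write $\lambda_j=\sum_a\gamma_a\rho_{aj}$ with $\rho_{aj}\in\bbZ$, and put
\begin{equation}
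L_a=\sum_j\rho_{aj}x_j\partial_j,\qquad Z_a=\hPhi_*L_a\qquad(a=1,\dots,\tau).
\end{equation}
The formal fields $Z_a$ do not depend on $\hPhi$, and $X^S=\sum\gamma_aZ_a$. Multiplied by $\sqrt{-1}$, they generate the \term{associated torus action}. They converge if and only if $X$ has an analytic normalization, and for real $X$ the real and complex problems are equivalent \cite{ZungPD}. We therefore work over $\bbC$.

A monomial field $V=x^k\partial_j$, where $k\in\bbN^n$ and $\bbN=\{0,1,\dots\}$, has degree $|k|=\sum k_i$. Its \term{weight} $\chi\in\bbZ^\tau$ is defined by $[L_a,V]=\chi_aV$. The corresponding small divisor is $\langle\gamma,\chi\rangle=\langle k,\lambda\rangle-\lambda_j$, so $V$ is resonant exactly when $\chi=0$.

Two families of convergence theorems concern us. In the first, one restricts the normal form and the small divisors. Bruno \cite{Bruno}, extending the work of Siegel, proved convergence when $X$ is formally proportional to $X^S$ and $\lambda$ satisfies his arithmetic condition $\omega$. Stolovitch \cite{Sto1,Sto2} treated commuting fields which, in normal form, span the same distribution as a Diophantine space of linear diagonal fields. Romanovski and Walcher \cite{RW} recently related this hypothesis to formal first integrals; see also the survey \cite{CW}. In the second family, integrability makes arithmetic conditions unnecessary \cite{Ito,ZungPD,ZungB}. Our starting point is the following theorem of Zung \cite{ZungR}, in which, as everywhere below, \term{rational} means meromorphic near $0$. If there are linearly independent commuting rational fields $X_1=X,\dots,X_p$ with $n-p$ independent common rational first integrals, then $X$ has an analytic normalization.

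The paper \cite{ZungR} asks how this theorem is related to that of Siegel--Bruno, and what happens when the first integrals are multi-valued Darboux functions. We will show that both theorems are cases of one necessary and sufficient condition, and we will answer the second question.

A \emph{natural bundle} will mean a vector bundle associated with a finite-dimensional algebraic representation of a group of jets of diffeomorphisms. Examples are tensor bundles and bundles of differential operators between them. We denote the Lie derivative by $\cL$, and the fraction field of $\hO$ by $\hM$.

\begin{define}
A \term{rational structure} $\cA$ is a finite family of non-zero rational sections of natural bundles, each taken up to a rational factor. A vector field $U$ \term{preserves} $\cA$, or is a \term{symmetry} of $\cA$, if
\begin{equation}\label{eq:sym}
A\wedge\cL_UA=0\qquad\text{for all }A\in\cA,
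\end{equation}
that is, if $\cL_UA$ is proportional to $A$. The coefficients of $U$ may lie in any differential field containing $\hM$.
\end{define}

To require $\cL_UB=0$, one puts the section $(1,B)$ in $\cA$. Thus first integrals, commuting fields, invariant forms, foliations and affine connections all give rational structures. Extensions of $\hM$ are allowed in order to take account of symmetries such as $e^{-1/x}\partial_y$.

\begin{define}
Let $X$ preserve $\cA$. The \term{spectrum} $\Sigma(\cA)\subset\bbC^\tau$ is the zero set of the ideal of all complex polynomials $b$ such that
\begin{equation}\label{eq:b}
b(\ad Z_1,\dots,\ad Z_\tau)\,U=0\qquad\text{for every symmetry $U$ of }\cA.
\end{equation}
It contains $0$, as one sees by taking $U=X$.

Given $\Sigma\subset\bbC^\tau$ and $m_*\in\bbN$, let $\omega(m)$ be the minimum of $1$ and of the numbers $\dist(\chi,\Sigma)$, where $\chi$ runs over the non-zero weights of monomial fields of degree between $m_*$ and $m$. We call $\Sigma$ a \term{Bruno set} if, for some $m_*$, the function $\omega$ is positive and
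\begin{equation}\label{eq:bruno}
\sum_j2^{-j}\log\frac1{\omega(2^j)}<\infty.
\end{equation}
\end{define}

The set $\{0\}$ is always a Bruno set. The hyperplane $\langle\gamma,\chi\rangle=0$ is one exactly when $\lambda$ satisfies Bruno's condition $\omega$.

\begin{thm}\label{thm:main}
For any analytic vector field $X$ as above, the following are equivalent:

i) $X$ has an analytic normalization;

ii) $X$ preserves a rational structure whose spectrum is $\{0\}$;

iii) $X$ preserves a rational structure whose spectrum is a Bruno set.
\end{thm}

The substance of the theorem is that iii) implies i). The spectrum depends only on the formal class of the pair $(X,\cA)$, and in the next two corollaries it is controlled by a short computation.

\begin{cor}\label{cor:comm}
Let $X_1=X,\dots,X_p$ be linearly independent commuting rational fields, and let $\mathfrak h$ be the space of $t\in\bbC^\tau$ such that $(\sum t_aZ_a)\wedge X_1\wedge\dots\wedge X_p=0$. If its annihilator $\mathfrak h^\perp$ is a Bruno set, then $X$ has an analytic normalization. This holds in each of the following cases:

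i) $X_1,\dots,X_p$ have $n-p$ independent common rational first integrals;

ii) $X^S\wedge X_1\wedge\dots\wedge X_p=0$ and $\lambda$ satisfies Bruno's condition $\omega$.
\end{cor}

Case i) is Zung's theorem, and case ii) with $p=1$ is the theorem of Bruno quoted above. Case ii) requires no first integral, and the distribution spanned by the $X_i$ need not be formally linearizable.

The hypotheses of the second corollary involve neither the normal form nor small divisors. A generic point is a point near $0$ outside a countable union of hypersurfaces, specified in Section \ref{sec:sym}.

\begin{cor}\label{cor:geom}
Let $X$ preserve a rational structure, and let $\mathfrak g$ be the Lie algebra of formal power series solutions of \eqref{eq:sym} at a generic point. Then $X$ has an analytic normalization in each of the following cases:

i) $\mathfrak g$ is nilpotent, of finite or infinite dimension;

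ii) $\dim\mathfrak g<\infty$, and $\langle k,\lambda\rangle\ne0$ for all $k\in\bbN^n\setminus\{0\}$.
\end{cor}

For example, a non-resonant vector field is analytically linearizable if and only if it preserves a rational affine connection, however small its divisors are. Case ii) is an analogue of a theorem of Malgrange on diffeomorphisms of $(\bbC,0)$, see \cite[Section 1]{Casale}.

Following \cite{ZungR}, we call $X$ \term{Darboux-integrable} if there are linearly independent commuting rational fields $X_1=X,\dots,X_p$ with $q=n-p$ independent common first integrals $F_i=\prod_lG_l^{c_{il}}$, where the $G_l$ are analytic and $c_{il}\in\bbC$. Let $J$ be the set of indices $j$ such that $\lambda_j\in\sum_{i\ne j}\bbZ\lambda_i$.

\begin{thm}\label{thm:darboux}
For each $\lambda\in\bbC^n\setminus\{0\}$, the following are equivalent:

i) every Darboux-integrable analytic vector field on $(\bbC^n,0)$ with eigenvalues $\lambda$ has an analytic normalization;

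ii) there is $B>0$ such that, for all $k\in\bbN^n$ and $\mu\in\{0\}\cup\{\lambda_j:j\in J\}$,
\begin{equation}\label{eq:exp}
\langle k,\lambda\rangle=\mu\qquad\text{or}\qquad|\langle k,\lambda\rangle-\mu|\ge e^{-B(|k|+1)}.
\end{equation}
\end{thm}

So Zung's theorem does not extend to all Darboux-integrable systems, but it does extend under a condition much weaker than Bruno's.

The proofs use the toric conservation principle of \cite{ZungR,JRZ}, but not the geometric approximation of \cite{ZungR}. The conservation principle says that the $Z_a$ solve the convergent linear system \eqref{eq:sym}. The polynomials \eqref{eq:b} turn this system into one which is diagonal on monomials, up to an error of high order, and this gives the estimate needed for a fast iteration.

\section{Symmetries and toric conservation}\label{sec:sym}

The following lemma is due to Walcher \cite{Walcher} for scalar semi-invariants, and to Zung \cite{ZungR} and Jiang--Ratiu--Zung \cite{JRZ} for first integrals and rational tensors. We adapt the argument to natural bundles.

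\begin{lem}\label{lem:cons}
i) Let $A\neq0$ be a formal section of a natural bundle with $\cL_XA=\kappa A$, $\kappa\in\hO$. There is $v\in\hO$ with $v(0)=0$, depending only on $\kappa$ and linearly on it, such that $e^vA$ is an eigenvector of every $\cL_{Z_a}$, and $\cL_{X^S}(e^vA)=\kappa(0)e^vA$.

ii) If $X$ preserves a rational structure, then so does every $Z_a$.

iii) If $F=\prod G_l^{c_l}$ with $G_l\in\hO$, and $X(F)=0$, then $X^S(F)=0$.
\end{lem}

\begin{proof}
i) Work in normalizing coordinates. The operator $X$ is invertible on the series without terms of weight zero. Hence there is a unique such series $v$ for which $\kappa'=\kappa+X(v)$ has weight zero. The section $A'=e^vA$ satisfies $\cL_XA'=\kappa'A'$.

In a suitable basis of the fibre, the $\cL_{L_a}$ are diagonal on monomial sections, with integer eigenvalues. They commute with $\cL_X-\kappa'$, so each weight component $A'_\chi$ satisfies
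\[
\cL_{X^N}A'_\chi=(\kappa'-\langle\gamma,\chi\rangle)A'_\chi.
\]
Jets of sections at $0$ form algebraic representations of jet groups, so $X^N$ acts nilpotently on them. If $A'_\chi\ne0$, its lowest homogeneous part therefore gives $\langle\gamma,\chi\rangle=\kappa'(0)=\kappa(0)$. At most one $\chi\in\bbZ^\tau$ has this property.

ii) Scale $A$ so that its components lie in $\hO$ and have no common factor. Then the factor $\kappa$ in $\cL_XA=\kappa A$ lies in $\hO$, and i) applies.

iii) We may assume that $c_l\neq0$ and that the $G_l$ are units or pairwise coprime irreducible series. Then $\sum c_lX(G_l)/G_l=0$ forces $\kappa_l=X(G_l)/G_l\in\hO$. The series $v_l$ given by i) satisfy $\sum c_lv_l=0$. So $F=\prod(e^{v_l}G_l)^{c_l}$, and $X^S(F)/F=\sum c_l\kappa_l(0)=0$.
\end{proof}

From now on the sections in $\cA$ are scaled to be analytic, and we write \eqref{eq:sym} as $DU=0$, where $D$ is a linear differential operator. Let $\cK$ be a differential field containing the coefficients of $D$. Take the $\cK$-vector space with basis the symbols $\partial^\beta U_j$, and let $\cN_\cK$ be its quotient by the span of all derivatives of the components of $DU$. The $\partial_j$ act on $\cN_\cK$, and $\cN_{\cK'}=\cK'\otimes_\cK\cN_\cK$ for any extension $\cK'$.

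\begin{lem}\label{lem:factor}
Let $D$ and $P$ be linear differential operators on vector fields, with coefficients in a differential subfield $\cK\subset\hM$. Suppose that $P$ kills all solutions of $DU=0$ in all differential extensions of $\hM$. Then $P=QD$ for a linear differential operator $Q$ with coefficients in $\cK$.
\end{lem}

\begin{proof}
The fraction field of the symmetric algebra of $\cN_{\hM}$ is a differential extension of $\hM$. In it, the classes of the $U_j$ form a solution, which we call universal. Hence the components of $PU$ vanish in $\cN_{\hM}$, and so in $\cN_\cK$. This is the assertion.
\end{proof}

We can now deduce the two corollaries from Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:comm}]
Let $\cA$ consist of the sections $(1,X_i)$. For $t\in\mathfrak h$ write $Z=\sum t_aZ_a=\sum f_iX_i$ with $f_i\in\hM$. By Lemma \ref{lem:cons}, $[X_j,Z]=0$, so $X_j(f_i)=0$. For a symmetry $U$ we then have $X_j(Uf_i)=U(X_jf_i)=0$. Consequently
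\[
[Z,U]=-\sum U(f_i)X_i,\qquad[Z,[Z,U]]=-\sum Z(Uf_i)X_i=0.
\]
(A nilpotency of this kind also underlies \cite{Bruno,Sto1,Sto2}.) So the polynomial $\langle t,\chi\rangle^2$ satisfies \eqref{eq:b}, and $\Sigma(\cA)\subset\mathfrak h^\perp$. In case i) the $Z_a$ kill the first integrals by Lemma \ref{lem:cons}, whence $\mathfrak h=\bbC^\tau$. In case ii) we have $\gamma\in\mathfrak h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
The components of the sections in $\cA$ and the coefficients of $D$ are holomorphic on a ball around $0$. They generate over $\mathbb Q$ a countable differential field $\cK$. A point of the ball is called \emph{generic} if all non-zero elements of $\cK$ are holomorphic and non-zero there. Evaluation at such a point embeds $\cK$ in $\bbC$ and identifies $\mathfrak g$ with the dual of $\bbC\otimes_\cK\cN_\cK$.

i) The components of an iterated bracket of $\ell$ symmetries define elements of $\cN_\cK^{\otimes\ell}$. For large $\ell$ they vanish on $\mathfrak g^\ell$, so they are zero. Hence these brackets vanish for symmetries with coefficients in any extension. As $Z_a$ is a symmetry, $\chi_a^{\ell-1}$ satisfies \eqref{eq:b}, and the spectrum is $\{0\}$.

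ii) The space $\cN_{\hM}$ has finite dimension. The bracket of $Z_a$ with the universal symmetry is a symmetry, so the substitution $U\mapsto[Z_a,U]$ defines an $\hM$-linear endomorphism $R_a$ of $\cN_{\hM}$ which commutes with the $\partial_j$. In a basis this reads $\partial_jR_a=[R_a,\Gamma_j]$, where $\Gamma_j$ is the matrix of $\partial_j$. Thus the traces of all powers of $R_a$ are constant, and its characteristic polynomial $b_a$ has coefficients in $\bbC$. By the Cayley--Hamilton theorem $b_a(\chi_a)$ satisfies \eqref{eq:b}, so the spectrum is finite.

Each weight belongs to only finitely many monomial fields. Otherwise, by Dickson's lemma, two of them would be $x^k\partial_j$ and $x^{k+k'}\partial_j$ with $k'\in\bbN^n\setminus\{0\}$, and then $\langle k',\lambda\rangle=0$. So in high degrees all weights are at distance at least $1$ from the spectrum, which is therefore a Bruno set.
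\end{proof}

\textbf{Remark.} Euler's equation shows how the spectrum detects divergence. The field
\begin{equation}\label{eq:euler}
X=x^2\partial_x+(y-x^2)\partial_y+z\partial_z
\end{equation}
has the divergent semisimple part $X^S=(y-\sum_{k\ge2}(k-1)!\,x^k)\partial_y+z\partial_z$. It preserves the frame $(X,z\partial_y,z\partial_z)$, whose symmetries are spanned by $X$, $X^S$ and $e^{-1/x}\partial_y$. With $Z_1=X^S$ the spectrum is $\{0,-1\}$, and $-1$ is the weight of all the $x^k\partial_y$. So in Corollary \ref{cor:geom} one can neither replace ``nilpotent'' by ``solvable'' nor omit the condition on $\lambda$.

\section{Scheme of the proof of Theorem \ref{thm:main}}\label{sec:scheme}

If i) holds, the sections $(1,Z_a)$ form a rational structure preserved by $X$, with spectrum $\{0\}$. Clearly ii) implies iii). We prove that iii) implies i) in three steps. The iteration goes back to Bruno \cite{Bruno}. The device of dividing by a function on a torus where it does not vanish is taken from Ito \cite{Ito} and Stolovitch \cite{Sto2}.

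\medskip
\textbf{Step 1: Norms adapted to a denominator.}

Order $\bbZ^n$ first by $|k|=\sum k_i$ and then lexicographically. The series $f=\sum_{k\in\bbZ^n}f_kx^k$ with well-ordered support form a differential field $\bbF$ containing $\hM$. Denote by $\ini f$ the first term of $f$ and by $\ord f$ its degree, and write $f=O(m)$ if $\ord f\ge m$. For fixed $\eta\in(0,\infty)^n$ and for $r>0$ put
\[
\|f\|_r=\sum_k|f_k|\,\eta^kr^{|k|}\in[0,\infty].
\]
For maps, vector fields and forms, take the least order and the sum of the norms of the coefficients. The norm is submultiplicative, and it does not increase when terms are deleted. By the geometric series,
\begin{equation}\label{eq:inv}
\|f-\ini f\|_r\le\tfrac12\|\ini f\|_r\quad\Longrightarrow\quad\|1/f\|_r\le2/\|\ini f\|_r.
\end{equation}
Given finitely many non-zero analytic germs $f$, we can choose $\eta_1\ll\dots\ll\eta_n\ll1$ so that each of them satisfies
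\begin{equation}\label{eq:dom}
\|f-\ini f\|_r\le\tfrac13\|\ini f\|_r\qquad\text{for all small }r.
\end{equation}
Indeed, the choice of $\eta$ takes care of the lowest homogeneous part, and a small $r$ takes care of the rest. In particular, any finite set of rational functions has finite norms for suitable $\eta$ and all small $r$.

Let $c\ge1$ be an integer. For a polynomial map $\phi=O(c)$ with homogeneous parts $\phi^{(i)}$, put
\[
|\phi|_r=r^{-c}\sum_ii^c\,\|\phi^{(i)}\|_r.
\]
This is a non-decreasing function of $r$. We say that $\phi$ is \term{$r$-small} if $|\phi|_r\le1$. In that case
\begin{equation}\label{eq:small}
\|\partial^\beta\phi\|_r\le\eta^{-\beta}r^{c-|\beta|}\qquad(|\beta|\le c).
\end{equation}
We write $m^+=\lceil3m/2\rceil$. The letter $C$ denotes constants which are independent of $m$, $r$ and $\phi$.

\medskip
\textbf{Step 2: Estimate for one block of Taylor coefficients.}

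Let $\hPhi$ be a formal normalization such that $\hPhi-\mathrm{id}$ has no resonant terms. It is obtained from any normalization by composing on the right, degree by degree, with maps which preserve $S$. Let $\Phi_m$ be the sum of its terms of degree less than $m$. The following lemma is proved in Section \ref{sec:almost}.

\begin{lem}\label{lem:block}
Suppose that $X$ preserves $\cA$ and that $\Sigma(\cA)$ is a Bruno set. There are $c$, $m_0\ge4c$, $N$, $\eta$ and $r_0$ such that, whenever $m\ge m_0$, $r\le r_0$ and $\Phi_m-\Phi_{m_0}$ is $r$-small,
\[
\|\Phi_{m^+}-\Phi_m\|_r\le r^{-c}\bigl(m/\omega(2m)\bigr)^N.
\]
\end{lem}

\textbf{Step 3: Iteration.}

We state the iteration in a form which will serve again in Section \ref{sec:darbouxfn}.

\begin{lem}\label{lem:iter}
Let $m_0\ge4c$ and $0<r_0<1$. Let $K\ge1$ be a non-decreasing function with $\sum2^{-j}\log K(2^j)<\infty$. Let $\cP_m$, $m\ge m_0$, be sets of polynomial maps, with $0\in\cP_{m_0}$. Suppose that for every $r\le r_0$ and every $r$-small $\phi\in\cP_m$ there is $\psi$, with terms of degrees between $m/2$ and $2m$, such that
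\[
\phi+\psi\in\cP_{m^+},\qquad\|\psi\|_r\le r^{-c}K(m).
\]
Put $m_{j+1}=m_j^+$. Then there are $\phi_j\in\cP_{m_j}$, with $\phi_0=0$, and a convergent series $\phi_\infty$ such that $\phi_\infty-\phi_j=O(m_j/2)$ for all $j$.
\end{lem}

\begin{proof}
Suppose that $|\phi_j|_{r_j}\le1-2^{-j}$, which is true for $j=0$. Take the corresponding $\psi$ and put $\phi_{j+1}=\phi_j+\psi$. As $m_j/2-c\ge m_j/4$, we have for $0<t\le1$
\[
|\psi|_{tr_j}\le t^{m_j/4}(2m_j)^cr_j^{-2c}K(m_j).
\]
Choose $t$ so that the right side equals $2^{-j-1}$, and put $r_{j+1}=tr_j$. Then $|\phi_{j+1}|_{r_{j+1}}\le1-2^{-j-1}$, and
\[
\log\frac1{r_{j+1}}=\Bigl(1+\frac{8c}{m_j}\Bigr)\log\frac1{r_j}+\frac4{m_j}\log\bigl(2^{j+1}(2m_j)^cK(m_j)\bigr).
\]
The $m_j$ grow geometrically, so $\prod(1+8c/m_j)$ converges and the last terms are summable. Hence $r_j$ decreases to some $r_\infty>0$. We have $|\phi_j|_{r_\infty}\le1$ for all $j$, so the formal limit of the $\phi_j$ converges.
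\end{proof}

By Lemma \ref{lem:block} and \eqref{eq:bruno}, we may apply this with $\cP_m=\{\Phi_m-\Phi_{m_0}\}$ and $K(m)=(m/\omega(2m))^N$. So $\hPhi$ converges, which proves Theorem \ref{thm:main}.

\section{Coordinates that almost linearize the torus action}\label{sec:almost}

This section is the proof of Lemma \ref{lem:block}. By an \emph{expression} we mean a rule
\[
F[\Phi](x)=F\bigl(x,(\partial^\beta\Phi(x))_{|\beta|\le\ell}\bigr),
\]
where $\ell\in\bbN$ and $F$ is holomorphic near $(0,(\partial^\beta\hPhi(0)))$. Expressions form a ring which is stable under differentiation. If $\Phi-\hPhi=O(m)$ with $m>\ell$, then $F[\Phi]-F[\hPhi]=O(m-\ell)$. Let $D_\Phi$ be the operator defining the symmetries of $\Phi^*\cA$. Its coefficients are expressions, because $\cA$ is analytic.

Let $b_i$ be finitely many generators of the ideal defined by \eqref{eq:b}. The operators $b_i(\ad L)=b_i(\ad L_1,\dots,\ad L_\tau)$ kill all symmetries of $\hPhi^*\cA$. Apply Lemma \ref{lem:factor}, with $\cK$ the fraction field of the ring of all $F[\hPhi]$, and clear denominators. We obtain an expression $\Delta$ with $\Delta[\hPhi]\ne0$, and operators $Q_i$ whose coefficients are expressions, such that the operators
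\begin{equation}\label{eq:E}
E_i[\Phi]=\Delta[\Phi]\,b_i(\ad L)-Q_i[\Phi]\,D_\Phi
\end{equation}
vanish for $\Phi=\hPhi$. Put $P_{ia}[\Phi]=Q_i[\Phi]D_\Phi L_a$.

Let $\ell\ge1$ bound the orders of the operators $E_i$, and the orders of the derivatives of $\Phi$ occurring in $E_i$, $P_{ia}$ and $\Delta$. Put
\[
d=\ord\Delta[\hPhi],\qquad c=\ell+d+1.
\]
Choose $m_0\ge\max(4c,m_*)$ so that $2m-2\ell-d\ge m^+$ for all $m\ge m_0$. For these $m$, all the series $\Delta[\Phi_m]$ have the same lowest homogeneous part, of degree $d$. Choose $\eta$ so that \eqref{eq:dom} holds for $\Delta[\Phi_{m_0}]$.

Now let $\Phi=\Phi_m$, and suppose that $\Phi-\Phi_{m_0}$ is $r$-small. If $F$ is $\Delta$ or a component of some $P_{ia}$, then \eqref{eq:small} and the Taylor expansion of $F$ give
\[
\|F[\Phi]-F[\Phi_{m_0}]\|_r\le Cr^{c-\ell}=Cr^{d+1}\qquad(r\le r_0),
\]
with $r_0$ independent of $m$. Decreasing $r_0$ and using \eqref{eq:inv}, we get
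\begin{equation}\label{eq:bounds}
\|P_{ia}[\Phi]\|_r\le C,\qquad\|1/\Delta[\Phi]\|_r\le Cr^{-d},\qquad\|d\Phi-I\|_r\le\tfrac12.
\end{equation}

Write $\hPhi=\Phi\circ(\mathrm{id}+U)$, so that $U=O(m)$, and write $\Phi^*Z_a=L_a+W_a$. The equality $(\mathrm{id}+U)^*(L_a+W_a)=L_a$ means that $W_a\circ(\mathrm{id}+U)=[L_a,U]$. Hence
\begin{equation}\label{eq:W}
W_a=[L_a,U]+O(2m-1).
\end{equation}
By toric conservation, $D_\Phi(L_a+W_a)=0$. Applying \eqref{eq:E} to $W_a$, we obtain
\[
\Delta[\Phi]\,b_i(\ad L)W_a=-P_{ia}[\Phi]+E_i[\Phi]W_a.
\]
The coefficients of $E_i[\Phi]$ are $O(m-\ell)$ and $W_a=O(m)$, so the last term is $O(2m-2\ell)$. Divide by $\Delta[\Phi]$ in $\bbF$ and keep the terms of degree less than $m^+$. If $V$ is the part of $U$ of degree less than $m^+$, then \eqref{eq:bounds} and \eqref{eq:W} give
\begin{equation}\label{eq:diag}
\|b_i(\ad L)[L_a,V]\|_r\le\|P_{ia}[\Phi]/\Delta[\Phi]\|_r\le Cr^{-d}.
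\end{equation}

The operator on the left multiplies a monomial of weight $\chi$ by $b_i(\chi)\chi_a$. The H\"ormander--\L ojasiewicz inequality \cite{Hormander}, applied to the real polynomial $\sum|b_i|^2$, gives $N$ such that
\[
\max_i|b_i(\chi)|\ge C^{-1}\left(\frac{\min(1,\dist(\chi,\Sigma(\cA)))}{1+\|\chi\|}\right)^N\qquad(\chi\in\bbC^\tau).
\]
A non-zero weight occurring in $V$ satisfies $\|\chi\|\le Cm$, and $|\chi_a|\ge1$ for some $a$. Summing \eqref{eq:diag} over $i$ and $a$, we find that the non-resonant part $V'$ of $V$ satisfies
\[
\|V'\|_r\le Cr^{-d}\bigl(m/\omega(2m)\bigr)^N.
\]

Finally, $\psi=\Phi_{m^+}-\Phi_m$ is the part of $V+(d\Phi-I)V$ of degree less than $m^+$, and it has no resonant terms. By \eqref{eq:bounds}, the resonant part of $V$ therefore has norm at most $\frac12\|V\|_r$. So $\|V\|_r\le2\|V'\|_r$ and $\|\psi\|_r\le3\|V'\|_r$. Since $c>d$, a last decrease of $r_0$ absorbs the constant. \qed

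\section{Analytic normalization of Darboux functions}\label{sec:darbouxfn}

To prove Theorem \ref{thm:darboux}, we first normalize the first integrals. This needs no arithmetic condition.

Let $G=(G_1,\dots,G_s)$ be non-zero analytic germs, and let $E\subset\bbC^s$ be a linear subspace. Suppose that $X(G_l)=\kappa_lG_l$, where $\kappa=(\kappa_l)$ is analytic with values in $E$. Consider the formal pairs $g=(\Phi,v)$, where $\Phi$ is tangent to the identity, $v\in\hO\otimes E$ and $v(0)=0$. They form a group with product $(\Phi,v)(\Phi',v')=(\Phi\circ\Phi',v\circ\Phi'+v')$. It acts on $\hO^s$ on the right by
\[
H^g=(e^{v_l}\,H_l\circ\Phi)_{l=1,\dots,s}.
\]
Call $H\in\hO^s$ \emph{normal} if $S(H_l)=\kappa_l(0)H_l$ for all $l$, and call $g$ a \emph{solution} if $G^g$ is normal. By Lemma \ref{lem:cons} i), there is a formal solution $\hat g$ whose first component is $\hPhi$.

\begin{lem}\label{lem:darbouxfn}
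For every $M$ there is a convergent solution $g=\hat g+O(M)$.
\end{lem}

\begin{proof}
For $\xi=(U,u)\in\hO^n\oplus(\hO\otimes E)$ put $\Lambda_H\xi=(U(H_l)+u_lH_l)_l$. For $\xi=O(2)$, put $1+\xi=(\mathrm{id}+U,u)$, and let $\exp\xi$ be the pair which acts as the exponential of $H\mapsto\Lambda_H\xi$. If $\xi,\xi'=O(m)$ with $m\ge2$, then modulo $O(2m-1)$
\begin{equation}\label{eq:group}
H^{1+\xi}\equiv H+\Lambda_H\xi,\qquad\exp\xi\equiv1+\xi,\qquad(1+\xi)(1+\xi')\equiv1+\xi+\xi'.
\end{equation}

We need the division algorithm of Grauert and Hironaka (see \cite{Grauert}), uniformly in $g$. Order the monomials $x^ke_l$ of $\hO^s$ first by $k$ and then by $l$. By Dickson's lemma there are finitely many $f_i=\Lambda_G\zeta_i$ such that the first term of every non-zero element of the module $\im\Lambda_G$ is divisible by some $\ini f_i$. Truncating, we may take the $\zeta_i$ to be polynomial. Let $d$ bound the orders of the $f_i$. On $\hO^s$ we use the norm $\sum\varepsilon_l\|H_l\|_r$. Choosing first $\varepsilon_1\gg\dots\gg\varepsilon_s>0$ and then $\eta$, we obtain \eqref{eq:dom} for all the $f_i$.

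For $g=(\Phi,v)$ and $\zeta=(V,w)$ put $\zeta^g=(\Phi^*V,\ w\circ\Phi-(\Phi^*V)(v))$. The map $\zeta\mapsto\zeta^g$ is bijective, and $\Lambda_{G^g}\zeta^g=(\Lambda_G\zeta)^g$. Since $f\mapsto f^g$ preserves first terms, the modules $\im\Lambda_{G^g}$ and $\im\Lambda_G$ have the same first terms. We claim the following.

\smallskip
$(*)$ \emph{If $f\in\im\Lambda_{G^g}+O(\ell)$, where $\ell\le\infty$, then $f=\Lambda_{G^g}(\sum a_i\zeta_i^g)+O(\ell)$ with $a_i\in\hO$ and $\ord a_i\ge\ord f-d$. If moreover $\|f_i^g-\ini f_i\|_r\le\frac12\|\ini f_i\|_r$ for all $i$, then $\sum\|a_i\|_r\|\ini f_i\|_r\le2\|f\|_r$.}
\smallskip

Indeed, distribute the terms of $f$ so that $f=\sum a_i\ini f_i+R$, with no term of $R$ divisible by any $\ini f_i$. Repeat with the error $\sum a_i(\ini f_i-f_i^g)$ in place of $f$. At each round the first monomial of the error increases and, under the norm hypothesis, its norm is at least halved. Summing over all rounds gives $f=\sum a_if_i^g+R$, with the stated bounds and with $R$ as before. Since $R\in\im\Lambda_{G^g}+O(\ell)$, its first term cannot have degree less than $\ell$. This proves $(*)$.

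Take $c=d+2$ and $m_0\ge\max(2M,8c)$, and let $g_0$ be the part of $\hat g$ of degree less than $m_0$. Let $\cP_m$ be the set of polynomial $\phi$ such that $g=g_0+\phi$ is a pair which agrees with a formal solution modulo $O(m)$. We check the hypothesis of Lemma \ref{lem:iter} with $K=1$. Let $\phi\in\cP_m$ be $r$-small, and write $g=(\Phi,v)$ and $H=G^g$. By \eqref{eq:small}, for $r\le r_0$ the norms of $H$, $d\Phi$, $dv$ and $\zeta_i^g$ are at most $C$, and $\|f_i^g-f_i\|_r\le Cr^{1+\ord f_i}$. So the norm hypothesis of $(*)$ holds if $r_0$ is small.

There is a solution $g(1+\xi)$ with $\xi=O(m)$. Put $\widehat H=H^{1+\xi}$, and split $\xi=\xi_0+\xi_1$ into its part of weight zero and the rest. We have $\widehat H-H=O(m)$, so \eqref{eq:group} gives $\widehat H=H+\Lambda_{\widehat H}\xi+O(2m-1)$. Let $H'$ be the sum of the non-normal terms of $H$. As $\widehat H$ is normal,
\[
-H'=\Lambda_{\widehat H}\xi_1+O(2m-1)=\Lambda_H\xi_1+O(2m-1).
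\]
Applying $(*)$ to $-H'$, we get $\zeta=(V,w)=O(m-d)$ with
\[
\|\zeta\|_r\le Cr^{-d},\qquad\Lambda_H(\zeta-\xi_1)=O(2m-1).
\]
It follows that $\Lambda_{\widehat H}(\zeta-\xi_1)=O(2m-d-1)$. By $(*)$ for the pair $g(1+\xi)$, with $\ell=\infty$, there is $\sigma=\zeta-\xi_1+O(2m-2d-1)$ such that $\Lambda_{\widehat H}\sigma=0$.

Now $\exp\sigma$ fixes $\widehat H$, and $\exp(-\xi_0)$ preserves normality. So
\[
g(1+\xi)\exp(\sigma)\exp(-\xi_0)=g+\bigl(d\Phi\cdot V,\ V(v)+w\bigr)+O(2m-2d-1)
\]
is a solution, where the equality comes from \eqref{eq:group}. Let $\psi$ be the part of $(d\Phi\cdot V,V(v)+w)$ of degree less than $m^+$. Since $2m-2d-1\ge m^+$, we have $\phi+\psi\in\cP_{m^+}$. Also $\psi=O(m/2)$, and $\|\psi\|_r\le Cr^{-d}\le r^{-c}$ if $r_0$ is small.

Lemma \ref{lem:iter} now gives a convergent pair $g_0+\phi_\infty=\hat g+O(M)$. It agrees with solutions to arbitrarily high order, so it is a solution.
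\end{proof}

\section{Proof of Theorem \ref{thm:darboux}}

In Steps 1--4 we assume \eqref{eq:exp} and consider a Darboux-integrable $X$. Put $\theta_i=dF_i/F_i$. We may assume that the $G_l$ are units or pairwise coprime irreducible germs, each occurring in some $F_i$. Then $\kappa_l=X(G_l)/G_l$ is analytic, and $\sum_lc_{il}\kappa_l=0$.

\medskip
\textbf{Step 1: Convergent invariant hypersurfaces.}

Let $y=\hPhi^{-1}(x)$ be the normalizing coordinates, and let $j\notin J$. We show that the hypersurface $y_j=0$ converges. There is a unique rational volume form whose contraction with $X_1\wedge\dots\wedge X_p$ is $\theta_1\wedge\dots\wedge\theta_q$. It is invariant under $X$, hence under $X^S$. Writing it as $f\,dy_1\wedge\dots\wedge dy_n$, we get $X^S(f)=-(\sum\lambda_i)f$.

Suppose that $f$ has neither a zero nor a pole along $y_j=0$. The first monomial $y^k$ of its restriction to $y_j=0$ then gives $\lambda_j=-\sum_{i\ne j}(k_i+1)\lambda_i$, a contradiction. So $y_j$ divides, in $\hO$, a non-zero analytic germ. Irreducible analytic germs remain irreducible in $\hO$, by Artin's approximation theorem \cite{Artin}. Hence $y_j$ is an analytic germ times a formal unit.

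Since $j\notin J$, every series in $y$ with eigenvalue $\lambda_j$ for $X^S$ is divisible by $y_j$. This applies to $X(y_j)$, so our analytic germ is a semi-invariant of $X$. For each $j\notin J$ we add it to the list of the $G_l$, with exponents $c_{il}=0$.

\medskip
\textbf{Step 2: Choice of analytic coordinates.}

Choose a set $I$ of $p$ indices for which the corresponding minor of the fields $\hPhi^*X_i$ is non-zero. Let $\hat\alpha_1,\dots,\hat\alpha_p$ be the combinations of the $dx_j$, $j\in I$, which are dual to these fields. The fields commute with $S$, so $\cL_S\hat\alpha_i=0$. Choose $d\ge0$ such that all the $\hPhi^*X_i$ and $\hat\alpha_i$ are $O(-d)$.

Apply Lemma \ref{lem:darbouxfn} with $E=\{v:\sum_lc_{il}v_l=0\ \forall i\}$ and a large $M$, and pull everything back by the resulting analytic map $\Phi$. We keep the same notation for the transformed objects. They have the following properties.

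a) We have $\theta_i=\sum_lc_{il}\,dH_l/H_l$ with $H$ normal, because $v$ takes values in $E$. Hence $\theta_i(L_a)$ is constant, and $\theta_i(S)=\sum_lc_{il}\kappa_l(0)=0$.

b) For $j\notin J$, the hypersurface of Step 1 is $x_j=0$. Indeed, its equation $H_l$ has order one and eigenvalue $\lambda_j$ for $S$, so it is $x_j$ times a unit. In particular $X^S$ is tangent to $x_j=0$.

c) Let $\alpha_i$ be the rational combinations of the $dx_j$, $j\in I$, dual to the $X_i$. For $M$ large, $X_i=O(-d)$ and $\alpha_i-\hat\alpha_i=O(d+1)$. This holds because their coefficients are quotients of expressions in $\Phi$ whose denominators do not vanish at $\hPhi$. Expanding in $\bbF$, we get $\alpha_i=\alpha_i^0+\alpha_i'$, where $\alpha_i^0=O(-d)$ is the part of weight zero and $\alpha_i'=O(d+1)$.

\medskip
\textbf{Step 3: The cohomological equation.}

Let $\mathfrak f$ be the Lie algebra of formal fields of order at least $2$ which are killed by all the $\theta_i$ and are tangent to $x_j=0$ for all $j\notin J$. Its elements are combinations of the $X_i$ over $\hM$. By a), b) and Lemma \ref{lem:cons} iii), it contains $X^S-S$. It is closed in the formal topology and, by a), stable under the $\ad L_a$. So it contains the weight components of its elements.

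The usual elimination of the non-resonant terms of $X^S$ can therefore be done with flows of elements of $\mathfrak f$. By the Campbell--Hausdorff formula there is $U=\sum u_iX_i\in\mathfrak f$ with $e^{\ad U}X^S=S$, and hence $e^{\ad U}Z_a=L_a$. Fix $a$ and put
\[
W=Z_a-L_a=\sum_iw_iX_i\in\mathfrak f,\qquad w_i=\alpha_i(W).
\]
We must show that $W$ converges. From $[X_j,Z_a]=0$ we get $X_j(w_i)=-\alpha_i([X_j,L_a])$. By a), $S$ is a rational combination of the $X_j$. Therefore \emph{$S(w_i)$ is a rational function.}

Next we show that \emph{$w_i$ has no terms of weight zero.} Put $Z(t)=e^{t\ad U}Z_a$ and write $Z_a-Z(t)=\sum w_i(t)X_i$. The $X_i$ commute with each other and with $Z_a$, so the equation $\dot Z(t)=[U,Z(t)]$ becomes
\[
\dot w_i(t)=U(w_i(t))+Z(t)(u_i),\qquad w_i(0)=0.
\]
The derivation $U$ raises orders in $\bbF$, so $e^{tU}$ is defined there, and $Z(t)=e^{tU}Z_ae^{-tU}$ as operators. Thus $\frac d{dt}(e^{-tU}w_i(t))=Z_a(e^{-tU}u_i)$, and
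\[
w_i=w_i(1)=L_a\Bigl(\int_0^1e^{(1-t)U}u_i\,dt\Bigr).
\]
A series in the image of $L_a$ has no terms of weight zero.

\medskip
\textbf{Step 4: Convergence.}

Condition \eqref{eq:exp} does not control all the divisors $\langle k,\lambda\rangle$ with $k\in\bbZ^n$, so we cannot simply invert $S$. Let $\Pi$ be the projection of $\bbF$ which keeps the monomials $x^k$ such that $\langle k,\lambda\rangle$ is zero or has modulus at least $e^{-B(|k|+d+1)}$. Choose $\eta$ anew, so that $X_i$, $\alpha_i$ and $S(w_i)$ have finite norms for small $r$. By Step 3,
\[
\|\Pi w_i\|_{e^{-B}r}\le e^{B(d+1)}\|S(w_i)\|_r<\infty.
\]
Hence $W_0=\sum(\Pi w_i)X_i$ has finite norm for small $r$.

Since $W\in\mathfrak f$, each of its monomials $x^{k'}\partial_j$ has $j\in J$ or $k'_j\ge1$. In both cases \eqref{eq:exp} shows that $\langle k',\lambda\rangle-\lambda_j$ is zero or has modulus at least $e^{-B(|k'|+1)}$. The monomials $x^k$ of $\alpha_i^0(x^{k'}\partial_j)$ satisfy $\langle k,\lambda\rangle=\langle k',\lambda\rangle-\lambda_j$ and $|k'|\le|k|+d$. Therefore $(1-\Pi)\alpha_i^0(W)=0$, and
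\[
W=W_0+TW,\qquad\text{where}\quad TY=\sum_i\bigl((1-\Pi)\alpha_i'(Y)\bigr)X_i.
\]
By c), $T$ raises orders and $\|TY\|_r\le Cr\|Y\|_r$. So $W=\sum_{j\ge0}T^jW_0$ has finite norm for small $r$. Thus every $Z_a$ converges, and ii) implies i).

\medskip
\textbf{Step 5: Necessity of the arithmetic condition.}

Suppose that ii) fails. Then there are $\mu$ as in ii) and exponents $k_\nu\in\bbN^n$, with $2\le|k_1|<|k_2|<\cdots$, such that the numbers $\delta_\nu=\langle k_\nu,\lambda\rangle-\mu$ satisfy $0<|\delta_\nu|\le e^{-\nu|k_\nu|}$. If $\mu=\lambda_j$ and infinitely many $x^{k_\nu}$ are divisible by $x_j$, we divide them by $x_j$ and replace $\mu$ by $0$. After passing to a subsequence, two cases remain. In both we put
\[
f=\sum_\nu x^{k_\nu},\qquad h=\sum_\nu\delta_\nu^{-1}x^{k_\nu},
\]
so that $f$ converges and $S(h)-\mu h=f$.

\emph{Case 1: $\mu=0$.} We use the classical time change $X=S/(1+f)$. It has $n-1$ independent first integrals $x^\beta$, with $\beta\in\bbC^n$ and $\langle\beta,\lambda\rangle=0$. It is linear in the formal coordinates $x_ie^{\lambda_ih}$, and so $Z_a=L_a-L_a(h)X$.

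\emph{Case 2: $\mu=\lambda_j\ne0$, $j\in J$, and $f$ does not depend on $x_j$.} Take $X=S+f\partial_j$. There is $k\in\bbZ^n$ with $j$-th entry zero and $\langle k,\lambda\rangle=\lambda_j$. The rational field $x^k\partial_j$ commutes with $X$ and is independent of it. These two fields have $n-2$ independent common first integrals $x^\beta$, with $\beta_j=0$ and $\langle\beta,\lambda\rangle=0$. Replacing the coordinate $x_j$ by $x_j-h$ makes $X$ linear, and so $Z_a=L_a+(L_a(h)-\rho_{aj}h)\partial_j$.

In both cases $X$ is Darboux-integrable with eigenvalues $\lambda$. The coefficient of $x^{k_\nu}$ in $L_a(h)$, respectively in $L_a(h)-\rho_{aj}h$, is $\chi_a/\delta_\nu$, where $\chi\in\bbZ^\tau$ satisfies $\langle\gamma,\chi\rangle=\delta_\nu\neq0$. For some $a$ this coefficient has modulus at least $e^{\nu|k_\nu|}$ for infinitely many $\nu$. So $Z_a$ diverges, and $X$ has no analytic normalization. \qed

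\section{Final remarks}

The spectrum of a union of two structures lies in the intersection of their spectra. Since spectra are algebraic sets, each $X$ has a smallest one, $\Sigma(X)$. Theorem \ref{thm:main} is then a dichotomy: either $\Sigma(X)=\{0\}$ and $X$ is analytically normalizable, or $\Sigma(X)$ is not a Bruno set. The idea of considering all rational invariants at once comes from Malgrange's nonlinear Galois theory \cite{Malgrange}. We have no general method for computing $\Sigma(X)$.

The summability condition \eqref{eq:bruno} cannot be relaxed in general. If $\alpha>0$ is irrational and is not a Bruno number, there are non-linearizable fields with eigenvalues $(1,-\alpha)$ \cite{PMY}. Their structure $\{(1,X)\}$ has its spectrum in the line $\langle\gamma,\chi\rangle=0$. On the other hand, Bruno \cite{Bruno} also proved convergence for some normal forms which are not proportional to $S$, and we do not claim to recover these variants.

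It is asked in \cite{ZungR} whether formal integrability and a Diophantine condition imply convergence. The field \eqref{eq:euler}, which commutes with $X^S$ and $z\partial_z$, shows that they do not. By Lemma \ref{lem:cons} iii) and Corollary \ref{cor:comm} ii), they do as soon as the commuting fields converge, even if the first integrals are only formal Darboux functions.

In Theorem \ref{thm:darboux} the small divisors enter through a single linear equation along a logarithmic foliation. Equations of this type were studied in codimension one by Berthier and Cerveau \cite{BC}. We do not know whether an exponential bound on the divisors can replace \eqref{eq:bruno} for every structure with a solvable Lie algebra of symmetries.

\end{document}
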